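\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{maindefn}[maintheo]{{\sc Definition}}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Lap}{\triangle}
\newcommand{\lcal}{{\mathcal L}}
\newcommand{\hcal}{{\mathcal H}}
\newcommand{\dcal}{{\mathcal D}}
\newcommand{\ocal}{{\mathcal O}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Exact intertwining on Anosov manifolds]
{Intertwining the geodesic flow with the wave and Schr\"odinger groups on Anosov manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
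On every closed Riemannian manifold with Anosov geodesic flow, we construct a quantization $Q$ which maps the symbols of order $m$ onto the pseudodifferential operators of order $m$, and which satisfies Egorov's theorem without remainder for both the wave group and the Schr\"odinger group. Its inverse $\lcal$ is a unitary intertwining operator between the quantum and classical evolutions. Anantharaman and Zelditch constructed such an operator on hyperbolic surfaces, between abstract completions of symbol spaces. We also show that the Anosov hypothesis is sharp in the following sense: on a closed orientable surface, the Anosov metrics form the $C^2$-interior of the set of metrics admitting an exact quantization.
\end{abstract}

\maketitle

\section{Introduction}

Egorov's theorem says that conjugation by the wave group acts on symbols by the geodesic flow, up to a remainder. On a compact hyperbolic surface, Anantharaman and Zelditch \cite{AZ2} removed this remainder at the level of Hilbert spaces. They constructed a unitary operator $\lcal:\hcal_W\to\hcal_{PS}$ which intertwines the Schr\"odinger evolution with the geodesic flow, and whose transpose sends Patterson-Sullivan distributions to Wigner distributions. Their construction relies on the harmonic analysis of the disc, and the target of $\lcal$ is an abstract completion. The quantization with exact Egorov property that it suggests is obtained only formally, and the results for the wave group are partial.

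In this article we show that hyperbolicity of the flow is enough, and that no symmetry is needed. Our main result, Theorem \ref{MAIN}, holds on all Anosov manifolds, in particular in variable negative curvature and in any dimension. It treats the two groups simultaneously, and it takes place in the ordinary symbol classes: every pseudodifferential operator has a smooth complete symbol which evolves exactly by the geodesic flow. What is lost, compared with \cite{AZ2}, is the closed formula. Our operator $\lcal$ depends on choices, and we do not claim that it coincides with theirs in constant curvature.

\subsection{Notation}
Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. We write $N=S^*M$, $\mu$ for the Liouville probability measure, $g^t$ for the geodesic flow, $X$ for its generator, and $U^tf=f\circ g^t$. As in \cite{AZ2}, the phase space is $N\times\R$, where $N\times(0,\infty)$ is identified with $T^*M\setminus0$ by $r=|\xi|$. It carries the two flows
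$$g^t(z,r)=(g^tz,r),\qquad G^t(z,r)=(g^{rt}z,r).$$
The class $S^m$ consists of the smooth functions with $\|\partial_r^la(\cdot,r)\|_{C^k(N)}\le C_{kl}\la r\ra^{m-l}$ for all $k,l$. On $\{r\ge1\}$ these are the usual symbols of type $(1,0)$. We denote by $\Psi^m$ the corresponding operators on $M$, and by $\Psi^m_{cl}$ the classical ones, with their Fr\'echet topologies. We fix a continuous linear map $\Op:C^\infty(N)\to\Psi^0_{cl}$ such that $\Op(f)$ has principal symbol $f$ and $\Op(1)=I$.

Let $P\in\Psi^1_{cl}$ be self-adjoint with principal symbol $|\xi|$. The main example is $P=\sqrt{-\Lap}$. The Schr\"odinger and wave evolutions are
$$\alpha^t(A)=e^{itP^2/2}Ae^{-itP^2/2},\qquad \beta^t(A)=e^{itP}Ae^{-itP}.$$
Fix an orthonormal basis with $P\phi_j=r_j\phi_j$, and put
$$\omega_{jk}=r_k-r_j,\qquad \rho_{jk}=\frac{r_j+r_k}2,\qquad W_{jk}(A)=\la A\phi_j,\phi_k\ra .$$
The Wigner distributions are $f\mapsto W_{jk}(\Op(f))$.

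\subsection{Exact quantizations and Patterson-Sullivan distributions}

\begin{maindefn}\label{DEF}
An \emph{exact quantization} is a continuous linear map $Q_0:C^\infty(N)\to\Psi^0_{cl}$ such that $Q_0(f)$ has principal symbol $f$ and
$$\beta^t(Q_0(f))=Q_0(f\circ g^t)\qquad\text{for all }t\in\R .$$
Its \emph{Patterson-Sullivan distributions} are $PS_{jk}(f)=W_{jk}(Q_0(f))$. For $a\in C^\infty(N\times\R)$, we define the matrix $Q(a)$ by
\begin{equation}\label{QDEF}
W_{jk}(Q(a))=(PS_{jk}\otimes\delta_{\rho_{jk}})(a)=PS_{jk}\big(a(\cdot,\rho_{jk})\big).
\end{equation}
\end{maindefn}

The name, and the evaluation at the midpoint $\rho_{jk}$, are borrowed from \cite{AZ2}. Like the distributions studied there, the $PS_{jk}$ are eigendistributions of the flow:
\begin{equation}\label{EIG}
PS_{jk}(f\circ g^t)=e^{it\omega_{jk}}PS_{jk}(f).
\end{equation}

\subsection{Statement of results}

\begin{maintheo}\label{MAIN}
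Assume that the geodesic flow of $M$ is Anosov. There is an exact quantization such that, for every $m\in\R$:
\begin{enumerate}
\item $Q:S^m\to\Psi^m$ is continuous, and $Q(a)$ has principal symbol $a$;
\item $Q:S^m\to\Psi^m$ is surjective;
\item for all $a\in S^m$ and all $t\in\R$,
$$\beta^t(Q(a))=Q(a\circ g^t),\qquad \alpha^t(Q(a))=Q(a\circ G^t);$$
\item $Q(\bar a)=Q(a)^*$, and $Q(b)=b(P)$ if $b=b(r)$ depends only on $r$.
\end{enumerate}
\end{maintheo}

In general $G^t$ does not preserve $S^m$, and the last identity in (3) is then understood through \eqref{QDEF}. It does preserve $C_c^\infty(N\times\R)$.

Let $\hcal_W$ be the space of Hilbert-Schmidt operators on $L^2(M)$. Let $\hcal_{PS}$ be the separated completion of $C_c^\infty(N\times\R)$ for the seminorm $\|a\|_{PS}^2=\sum_{j,k}|(PS_{jk}\otimes\delta_{\rho_{jk}})(a)|^2$. Setting $\lcal=Q^{-1}$, we obtain the following extension of the main theorem of \cite{AZ2}.

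\begin{maintheo}\label{HILB}
Under the same hypothesis, $\lcal:\hcal_W\to\hcal_{PS}$ is unitary, and
$$\lcal\circ\alpha^t=G^t\circ\lcal,\qquad \lcal\circ\beta^t=g^t\circ\lcal .$$
The $PS_{jk}\otimes\delta_{\rho_{jk}}$ form an orthonormal basis of $\hcal_{PS}^*$, which the transpose of $\lcal$ sends to the $W_{jk}$. Moreover, $\lcal$ is an isomorphism of Fr\'echet spaces $\Psi^m\to S^m/\ker Q$ for every $m$.
\end{maintheo}

The main ingredient is purely dynamical. Correlations normally decay no faster than the Ruelle resonances allow. We show that all the resonances can be removed at once, in one time direction for each piece of a splitting of the identity. Below, $\|\cdot\|_k$ is the norm of $H^k(N)$.

\begin{maintheo}\label{SPLIT}
Assume that the geodesic flow is Anosov. There are continuous linear maps $A_\pm:C^\infty(N)\to C^\infty(N)$, with $A_\pm1=0$ and $A_+f+A_-f=f-\mu(f)$, and a constant $C_0$ such that, for all $k,L\ge0$,
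$$\|A_\pm(f\circ g^{\pm t})\|_k\le C_{k,L}\,e^{-Lt}\|f\|_{C_0(k+L+1)},\qquad t\ge0 .$$
\end{maintheo}

The proof applies to any smooth Anosov flow which is exponentially mixing for a smooth invariant volume.

\subsection{Semiclassical consequences}
For $a\in C_c^\infty(T^*M\setminus0)$, put $a_h(z,r)=a(z,hr)$ and $Q_h(a)=Q(a_h)$.

\begin{maincor}\label{SEMI}
In the setting of Theorem \ref{MAIN}, for every $n$ there are $C,s$ such that, for all $j,k$,
$$|PS_{jk}(f)-W_{jk}(\Op(f))|\le C\la\rho_{jk}\ra^{-1}\la\omega_{jk}\ra^{-n}\|f\|_s .$$
The operator $Q_h(a)$ is a semiclassical pseudodifferential operator with principal symbol $a$. For $P=\sqrt{-\Lap}$, all $h>0$ and all $t\in\R$,
$$e^{-ith\Lap/2}\,Q_h(a)\,e^{ith\Lap/2}=Q_h(a\circ G^t).$$
\end{maincor}

\subsection{Sharpness}
One might hope that every closed manifold has an exact quantization. This is false, and on surfaces the Anosov metrics are the only ones for which it holds robustly.

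\begin{maintheo}\label{SHARP}
Let $M$ be a closed connected orientable surface, and take $P=\sqrt{-\Lap}$. A smooth metric is Anosov if and only if all the smooth metrics in some $C^2$-neighbourhood of it admit an exact quantization.
\end{maintheo}

In \S\ref{s:further} we also show that the Schr\"odinger relation alone fails for some metrics, and that positivity cannot be added to Theorem \ref{MAIN}.

\subsection{Relations to other work}
Patterson-Sullivan distributions were introduced in \cite{AZ1}. They, and their relation to Wigner distributions, were extended to locally symmetric spaces in \cite{HS,HHS}, and described through Ruelle resonant states in \cite{GHW}. On hyperbolic surfaces, related questions are studied in \cite{GH,F,Han}. All these works use boundary values or representation theory. The question of finding invariant distributions asymptotic to the Wigner distributions is raised in \cite{Z2}; Corollary \ref{SEMI} provides such distributions on Anosov manifolds.

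For non-algebraic Anosov systems, Faure and Tsujii \cite{FT1,FT2} extract a quantum dynamics from the transfer operator, with an exact Egorov formula in the case of prequantum maps. The recent preprint \cite{Em} derives in this spirit an effective wave generator from an Anosov geodesic flow. In that approach the quantum generator is produced by the dynamics. Here $P$ is prescribed, and may be the square root of the laplacian itself.

The only deep input in Theorem \ref{MAIN} is Liverani's theorem on exponential mixing \cite{L}. The escape of high frequencies along stable and unstable cones (Lemma \ref{ESC}) is the mechanism of \cite{FS,DZ}. Solving a cohomological equation by comparing forward and backward integrals goes back to \cite{LMM}, and to \cite{G} in its microlocal form. The eigendistributions of \S\ref{s:free} are twisted versions of the invariant distributions of \cite{G}. The new step is the iteration of \S\ref{s:split}. It gives superexponential decay, which is what makes the correction to $\Op$ pseudodifferential.

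\section{Mixing and escape of frequencies}

Until the end of \S\ref{s:inter}, the flow is Anosov. Fix a metric on $N$ whose volume is $\mu$, and let $\Lambda=(1-\Lap_N)^{1/2}$. Let $(e_i)_{i\ge0}$ be an orthonormal eigenbasis, with $\Lambda e_i=\Lambda_ie_i$ and $e_0=1$. We write $\|f\|_s=\|\Lambda^sf\|$, where $\|\cdot\|$ is the $L^2$ norm. We denote by $\Pi_R$ the spectral projector of $\Lambda$ on $[0,R]$, and by $L^2_0$ the functions of mean zero.

\subsection{Mixing}
By \cite{L}, correlations of $C^1$ functions under a contact Anosov flow decay exponentially. Using Sobolev embedding and interpolating with the unitarity of $U^t$, we get $\theta>0$ such that
\begin{equation}\label{MIX}
|\la U^tf,f'\ra|\le Ce^{-\theta|t|}\|f\|_1\|f'\|_1\qquad\text{whenever }\mu(f)=0 .
\end{equation}

\begin{lem}\label{TWO}
There is $K_0$ such that, for $R\ge2$ and $T\ge K_0\log R$, every $v\in L^2_0$ can be written $v=v'+v''$ in $L_0^2$, with
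$$\Pi_Rv'=0,\qquad \Pi_RU^Tv''=0,\qquad \|v'\|,\|v''\|\le3\|v\| .$$
\end{lem}

\begin{proof}
Work in $L^2_0$, and put $\Pi=\Pi_R$ and $\Pi'=U^{-T}\Pi U^T$. By \eqref{MIX}, $\|\Pi\Pi'\|\le CR^2e^{-\theta T}\le\frac12$ if $K_0$ is large. The vector $w=(1-\Pi\Pi')^{-1}\Pi v$ lies in the range of $\Pi$. Hence $v''=(1-\Pi')w$ satisfies $\Pi'v''=0$, $\Pi v''=\Pi v$ and $\|v''\|\le2\|v\|$.
\end{proof}

\subsection{Escape}
Let $\Phi^t$ be the canonical lift of $g^t$ to $T^*N$. There is a continuous invariant splitting $T^*N=E_0^*\oplus E_+^*\oplus E_-^*$, where $E_+^*\oplus E_-^*$ is the annihilator of $X$. The flow is bounded on $E_0^*$. As $t\to+\infty$, $\Phi^{\pm t}$ expands $E^*_\pm$ and contracts $E_\mp^*$ exponentially. Let $\Omega_0,\Omega_\pm$ be the sets of covectors whose component in $E_0^*$, $E_\pm^*$ is non-zero. These three open cones cover $T^*N\setminus0$.

\begin{lem}\label{ESC}
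Let $B$ be a pseudodifferential operator of order $0$ on $N$ with $\WF(B)\subset\Omega_\pm$. There is $c>0$ such that, for every $K$,
$$\|(1-\Pi_R)\,BU^{\pm t}\,\Pi_{ce^{ct}R}\|=O(R^{-\infty})\quad\text{uniformly for }0\le t\le K\log R .$$
\end{lem}

\begin{proof}
We treat the sign $+$. Choose closed conic neighbourhoods $\Gamma'\subset\operatorname{int}\Gamma$ of $E_+^*\setminus0$, with $\WF(B)\subset\Gamma\subset\Omega_+$. Choose $B'$ of order $0$ with $\WF(B')\subset\Gamma$ and $\WF(1-B')\cap\Gamma'=\emptyset$. There is $\tau>0$ such that $\Phi^t\Gamma\subset\Gamma'$, and $|\Phi^t\zeta|\ge8|\zeta|$ on $\Gamma$, for all $t\ge\tau$. Let $\chi$ be smooth, zero on $(-\infty,\frac12]$ and equal to $1$ on $[1,\infty)$. Put $\chi_R=\chi(\Lambda/R)$ and $B_R=B'\chi_R$.

Let $A$ be $\chi_RB$ or $B_R$. It is a semiclassical operator of order $0$, with parameter $1/R$ and wavefront set in $\Gamma\cap\{|\zeta|\ge\frac12\}$. For $\tau\le t\le2\tau$, the wavefront set of $U^{-t}AU^t$ therefore lies in $\Gamma'\cap\{|\zeta|\ge4\}$, where $B_{2R}$ is microlocally the identity. Consequently
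$$\|AU^tf\|\le C\|B_{2R}f\|+C_mR^{-m}\|f\|,$$
with $C\ge1$ independent of $m$ and $R$. For $t\ge\tau$ we apply this $n=\lfloor t/\tau\rfloor$ times:
$$\|\chi_RBU^tf\|\le C^n\|B_{2^nR}f\|+nC^nC_mR^{-m}\|f\| .$$
The first term vanishes on the range of $\Pi_{2^{n-1}R}$. The second is $O(R^{-\infty})\|f\|$, because $nC^n$ is at most a fixed power of $R$. For $0\le t\le\tau$, the map $\Phi^t$ changes lengths by a bounded factor, so $\chi_RBU^t\Pi_{c'R}=O(R^{-\infty})$ for small $c'$. Since $1-\Pi_R=(1-\Pi_R)\chi_R$, the lemma follows.
\end{proof}

\section{Superexponential splitting}\label{s:split}

We prove Theorem \ref{SPLIT} by duality. Put $U=U^1$. For a sequence $\psi=(\psi(n))_{n\in\Z}$ of distributions on $N$, let
$$(\nabla\psi)(n)=\psi(n)-U\psi(n-1).$$
Let $\delta_nv$ be the sequence equal to $v$ at time $n$ and to $0$ elsewhere. We want to solve $\nabla\psi=\delta_0v$ with decay in both time directions.

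For an integer $T>0$, let $[v]_T(n)=U^nv$ for $0\le n<T$, and $[v]_{-T}(n)=-U^nv$ for $-T\le n<0$, both being zero at other times. Then
\begin{equation}\label{MOVE}
\nabla[v]_{\pm T}=\delta_0v-\delta_{\pm T}U^{\pm T}v .
\end{equation}
This allows us to move a source in time. We use it to raise the frequency of the source, without passing through low frequencies on the way.

\subsection{One step}

\begin{lem}\label{STEP}
There is $K\ge1$ with the following property. For $R\ge2$ and $v\in L^2_0$ with $\Pi_Rv=0$, there are sequences $\psi,F$ in $L^2_0$, supported in $|n|\le K\log R$, such that $\nabla\psi=\delta_0v-F$ and
$$\Pi_{R^2}F(n)=0,\qquad\sum_n\|F(n)\|\le K\|v\|,\qquad\|\psi(n)\|_{-2m}\le C_mR^{-m}\|v\|$$
for all $n\in\Z$ and all integers $m\ge1$. The constants $C_m$ do not depend on $R$ or $v$.
\end{lem}

\begin{proof}
Assume $\|v\|=1$. Take a pseudodifferential partition of unity $B_0+B_++B_-=I$ with $\WF(B_\bullet)\subset\Omega_\bullet$. Compressing each $B_\bullet$ to $L_0^2$ changes it by a smoothing operator, so we may work in $L^2_0$. Put $v_\bullet=B_\bullet^*v$. Let $T=\lceil K_1\log R\rceil$, where $K_1\ge3K_0$ is so large that $ce^{cT}\ge R$ for all $R\ge 2$. Here $c$ is given by Lemma \ref{ESC} for $B_\pm$.

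\emph{The hyperbolic parts.} The adjoint of Lemma \ref{ESC} gives $\|\Pi_{ce^{ct}R}U^{\mp t}v_\pm\|=O(R^{-\infty})$ for $0\le t\le T$. Hence
\begin{equation}\label{HYP}
\|U^{\mp t}v_\pm\|_{-m}\le C_mR^{-m}\quad(0\le t\le T),\qquad\|\Pi_{R^2}U^{\mp T}v_\pm\|=O(R^{-\infty}).
\end{equation}

\emph{The neutral part.} Let $\varphi\in C_c^\infty(\R;[0,1])$ equal $1$ on $[-1,1]$. Define $\Theta=1-\varphi(-iX/\sqrt R)$ by the spectral theorem; it commutes with $U$. We claim that
\begin{gather}
\|\Theta w\|_{-2m}\le C_mR^{-m}\|w\|\quad(w\in L^2),\label{TH1}\\
\|(1-\Theta)v_0\|=O(R^{-\infty}),\qquad\|\Pi_{R^2}\Theta(1-\Pi_{R^3})\|=O(R^{-\infty}).\label{TH2}
\end{gather}
The bound \eqref{TH1} is dual to $\|\Theta f\|\le R^{-m}\|X^{2m}f\|$. Next, $X$ is elliptic on $\WF(B_0)$, so $\|B_0u\|_m\le C_m(\|X^mu\|+\|u\|)$. Taking $u=(1-\Theta)f$ gives
$$|\la(1-\Theta)v_0,f\ra|\le\|v\|_{-m}\|B_0u\|_m\le C_mR^{-m/2}\|f\| .$$
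Finally, $1-\Theta=\frac{\sqrt R}{2\pi}\int\hat\varphi(\sqrt R\,t)U^t\,dt$. The times $|t|\ge1$ contribute $O(R^{-\infty})$. For $|t|\le1$, the boundedness of $U^t$ on $H^{-m}$ gives $\|\Pi_{R^2}U^t(1-\Pi_{R^3})\|\le C_mR^{-m}$. This proves \eqref{TH2}.

Write $v_0=v'+v''$ by Lemma \ref{TWO} at frequency $R^3$, and set
$$\psi'=[v_+]_{-T}+[v_-]_T+[\Theta v'']_T .$$
By \eqref{HYP} and \eqref{TH1}, $\psi'$ satisfies the bound required of $\psi$. By \eqref{MOVE}, $\nabla\psi'=\delta_0v-F'$, where
$$F'=\delta_{-T}U^{-T}v_++\delta_0\big((1-\Theta)v_0+\Theta v'\big)+\delta_T\big(U^Tv_-+\Theta U^Tv''\big).$$
The $F'(n)$ are bounded in $L^2$ independently of $R$. By \eqref{HYP} and \eqref{TH2}, $\|\Pi_{R^2}F'(n)\|=O(R^{-\infty})$.

\emph{Removing the error.} For each $n\in\{-T,0,T\}$, write $\Pi_{R^2}F'(n)=w'+w''$ by Lemma \ref{TWO} at frequency $R^2$. Add to $\psi'$ the sequence $[w'']_T$ translated by $n$, which is $O(R^{-\infty})$ in $L^2$. This replaces the term $\delta_nF'(n)$ by
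$$\delta_n\big((1-\Pi_{R^2})F'(n)+w'\big)+\delta_{n+T}U^Tw'',$$
whose entries are annihilated by $\Pi_{R^2}$. The resulting sequences are supported in $|n|\le2T$ and have all the stated properties.
\end{proof}

\subsection{Proof of Theorem \ref{SPLIT}}
Let $v\in L^2_0$ satisfy $\|v\|=1$ and $\Pi_Rv=0$, with $R\ge2$. Put $R_l=R^{2^l}$ and $F_0=\delta_0v$. Given $F_l$, apply Lemma \ref{STEP} with parameter $R_l$ to each of its entries, translate in time and add. This gives $\psi_l$ and $F_{l+1}$ with $\nabla\psi_l=F_l-F_{l+1}$. By induction, $F_l$ is supported in $|n|\le K\log R_l$, is annihilated by $\Pi_{R_l}$, and satisfies $\sum_n\|F_l(n)\|\le K^l$. Therefore $\psi_l$ is supported in $|n|\le2K\log R_l$, and
$$e^{L|n|}\|\psi_l(n)\|_{-2m}\le C_mK^lR_l^{2KL-m}.$$
Now $\sum_lK^lR_l^{-1}$ is bounded independently of $R\ge 2$, and $F_l(n)\to0$ in $H^{-1}$. So $\psi=\sum_l\psi_l$ solves $\nabla\psi=\delta_0v$, and
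\begin{equation}\label{DECAY}
\|\psi(n)\|_{-2m}\le C_me^{-L|n|}R^{-p}\qquad\text{if }m\ge p+2KL+1,\quad p,L\ge0 .
\end{equation}

We apply this to $v=e_i$, with $R=\Lambda_i/2$, when $\Lambda_i\ge4$. For the finitely many remaining $i\ge1$, Lemma \ref{TWO} and \eqref{MOVE} replace $\delta_0e_i$ by two sources annihilated by $\Pi_2$, so \eqref{DECAY} holds for them too.

Define $\psi_i^-=\psi(0)$ and $\psi_i^+=-U\psi(-1)$. The equation $\nabla\psi=\delta_0e_i$ says that $\psi_i^++\psi_i^-=e_i$, and that $U^n\psi_i^-=\psi(n)$ and $U^{-n}\psi_i^+=-\psi(-n)$ for $n\ge1$. Hence, for $m$ as in \eqref{DECAY} and real $t\ge0$,
$$\|U^{\mp t}\psi_i^\pm\|_{-2m}\le Ce^{-Lt}\Lambda_i^{-p}.$$
Set $A_\pm f=\sum_{i\ge1}\la f,\psi_i^\pm\ra e_i$. Then $A_\pm1=0$, $A_+f+A_-f=f-\mu(f)$, and
$$\|A_\pm U^{\pm t}f\|_k\le Ce^{-Lt}\|f\|_{2m}\sum_i\Lambda_i^{k-p}.$$
By Weyl's law, the sum converges for $p=k+\dim N+1$. \qed

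\section{Construction of the Patterson-Sullivan distributions}

\subsection{Existence of an exact quantization}
Write $\dcal A=i[P,A]$. We first recall that the constants in Egorov's theorem grow at most exponentially.

\begin{lem}\label{EGO}
For every continuous seminorm $p$ on $\Psi^0_{cl}$, there are a continuous seminorm $p'$ and a constant $C$ such that $p(\beta^tA)\le e^{C|t|}p'(A)$.
\end{lem}

\begin{proof}
Let $\la P\ra=(1+P^2)^{1/2}$. For each $n$, an operator $A\in\Psi^0_{cl}$ can be written uniquely as $\sum_{l<n}\Op(a_l)\la P\ra^{-l}+A_n$, with $A_n\in\Psi^{-n}_{cl}$. The topology is defined by the norms $\|a_l\|_{C^k}$ and $\|\la P\ra^{s+n}A_n\la P\ra^{-s}\|_{L^2\to L^2}$. By the symbol calculus,
$$\dcal\Op(f)=\Op(Xf)+\sum_{1\le l<n}\Op(D_lf)\la P\ra^{-l}+Z_n(f),$$
where $D_l:C^\infty(N)\to C^\infty(N)$ and $Z_n:C^\infty(N)\to\Psi^{-n}_{cl}$ are continuous. The components of $\beta^tA$ therefore solve
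$$\dot a_l=Xa_l+\sum_{l'<l}D_{l-l'}a_{l'},\qquad\dot A_n=\dcal A_n+\sum_{l<n}Z_{n-l}(a_l)\la P\ra^{-l}.$$
This system is triangular. The norm of $U^t$ on $C^k$ grows at most exponentially, and $\beta^t$ preserves the weighted operator norms above. Duhamel's formula and induction give the result.
\end{proof}

\begin{prop}\label{EXIST}
There is an exact quantization $Q_1$ with $Q_1(1)=I$ and $Q_1(\bar f)=Q_1(f)^*$.
\end{prop}

\begin{proof}
The defect $E(f)=\dcal\Op(f)-\Op(Xf)$ is a continuous map into $\Psi_{cl}^{-1}$, and $E(1)=0$. Define
$$Y(f)=\int_0^\infty\beta^{-t}E(A_+U^tf)\,dt-\int_{-\infty}^0\beta^{-t}E(A_-U^tf)\,dt .$$
By Lemma \ref{EGO} and Theorem \ref{SPLIT}, each seminorm of the integrands is bounded by $Ce^{-|t|}\|f\|_s$ for some $s$. So $Y:C^\infty(N)\to\Psi^{-1}_{cl}$ is continuous, and $Y(1)=0$. Differentiating the integrands in $t$, we obtain
$$Y(Xf)-\dcal Y(f)=-E(A_+f)-E(A_-f)=-E(f).$$
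Thus $Q'=\Op-Y$ satisfies $\dcal Q'(f)=Q'(Xf)$, which means that $\beta^{-t}Q'(U^tf)$ is constant in $t$. Take $Q_1(f)=\frac12\big(Q'(f)+Q'(\bar f)^*\big)$.
\end{proof}

\subsection{A family of independent eigendistributions}\label{s:free}
To make $Q$ surjective, we shall modify $Q_1$ by smoothing operators. This requires many independent eigendistributions of the flow.

Take a non-periodic point $z_0\in N$, and flow-box coordinates $(s,y)$ centred at $z_0$, so that $X=\partial_s$ and $d\mu=\varrho(y)\,ds\,dy$. After a linear change of $y$, we may assume that $dy_1\in\Omega_+\cap\Omega_-$ and $1<|dy_1|<2$ near $z_0$. Choose $B$ of order $0$, with $\WF(B)\subset\Omega_+\cap\Omega_-$, which is microlocally the identity near $\pm dy_1(z_0)$. Let $c$ be given by Lemma \ref{ESC} for both signs, and fix $T_0\ge1$ with $ce^{cT_0}\ge5$.

Since $z_0$ is not periodic, the coordinates extend to an embedded tube $\{|s|\le T_0+1,\ |y|\le\epsilon\}$. Choose smooth functions $\chi_0(s),\chi_1(y)\ge0$, supported sufficiently close to $0$, with $\int\chi_0=\int\chi_1^2\varrho=1$. For real $\omega,\eta$, put
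\begin{gather*}
f_{\omega,\eta}=\chi_0(s)\chi_1(y)e^{i(\omega s+\eta y_1)},\\
w_{\omega,\eta}(f)=\int_\R e^{-i\omega t}\la U^t(f-\mu(f)),f_{\omega,\eta}\ra\,dt .
\end{gather*}
The integral converges by \eqref{MIX}. We have $w_{\omega,\eta}(1)=0$ and
\begin{equation}\label{WEIG}
w_{\omega,\eta}(U^tf)=e^{i\omega t}w_{\omega,\eta}(f),\qquad\overline{w_{\omega,\eta}(\bar f)}=w_{-\omega,-\eta}(f).
\end{equation}

\begin{lem}\label{FREE}
Uniformly for $R\le|\eta|,|\eta'|\le2R$ and $|\omega|,|\omega'|\le\sqrt R$, with $R\ge2$:
\begin{enumerate}
\item $|w_{\omega,\eta}(f)|\le C_mR^{-m}\|f\|_{m+1}$ for every $m\ge0$;
\item $w_{\omega,\eta}(f_{\omega,\eta})=1+O(R^{-\infty})$;
\item $w_{\omega,\eta}(f_{\omega',\eta'})=O(|\eta-\eta'|^{-1})$ if $\eta\ne\eta'$.
\end{enumerate}
\end{lem}

\begin{proof}
The semiclassical wavefront set of $f_{\omega,\eta}$, with parameter $1/R$, lies in $\{\pm\kappa\,dy_1:1\le\kappa\le2\}$ over its support. So, modulo $O(R^{-\infty})$ in $L^2$,
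$$f_{\omega,\eta}=\Pi_{5R}f_{\omega,\eta}=B^*(1-\Pi_R)f_{\omega,\eta},\qquad\mu(f_{\omega,\eta})=0 .$$
Also $\|f_{\omega,\eta}\|_s\le C_sR^s$ for $s\ge0$. By \eqref{MIX}, the times $|t|\ge K\log R$ contribute $O(R^{1-\theta K})\|f\|_1$ to $w_{\omega,\eta}(f)$, and $K$ is arbitrary. For $|t|\le K\log R$, the adjoint of Lemma \ref{ESC} gives $\|U^{-t}f_{\omega,\eta}\|_{-m-1}=O(R^{-m-1})$. This proves (1).

For $T_0\le|t|\le K\log R$, Lemma \ref{ESC} gives $\la U^tf_{\omega',\eta'},f_{\omega,\eta}\ra=O(R^{-\infty})$. The integral over $|t|\le T_0$ is computed in the tube. We find
$$w_{\omega,\eta}(f_{\omega',\eta'})=\hat\chi_0(\omega-\omega')\int\chi_1(y)^2e^{i(\eta'-\eta)y_1}\varrho(y)\,dy+O(R^{-\infty}),$$
which implies (2) and (3).
\end{proof}

We now abbreviate a pair $(j,k)$ by $\nu$.

\begin{prop}\label{DUAL}
There is an exact quantization $Q_0$, with $Q_0(1)=I$ and $Q_0(\bar f)=Q_0(f)^*$, and there are functions $h_\nu\in C^\infty(N)$ such that $\|h_\nu\|_s\le C_s\la\rho_\nu\ra^{C_s}$ for all $s$, and
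$$PS_{\nu'}(h_\nu)=\delta_{\nu\nu'}\qquad\text{whenever }|\rho_{\nu'}-\rho_\nu|\le1 .$$
\end{prop}

\begin{proof}
Number the pairs $j\le k$ by $n=0,1,\dots$, in order of increasing $\rho_{jk}$. By Weyl's law, $\rho_{jk}\sim Cn^{1/(2d)}$. Let $n_0$ be a large integer. Put $\eta_{jk}=(n+n_0)^4$ for $j\le k$, and $\eta_{kj}=-\eta_{jk}$ for $j<k$. Let $f_\nu=f_{\omega_\nu,\eta_\nu}$, and
$$w_{jk}=w_{\omega_{jk},\eta_{jk}}\quad(j\ne k),\qquad w_{jj}=w_{0,\eta_{jj}}+w_{0,-\eta_{jj}} .$$
Choose $s_0\ge0$ such that $\|Q_1(f)\|_{L^2\to L^2}\le C\|f\|_{s_0}$, and define $Q_0$ by
$$W_\nu(Q_0(f))=W_\nu(Q_1(f))+|\eta_\nu|^{s_0+1}w_\nu(f).$$
For large $n_0$ we have $|\omega_\nu|\le|\eta_\nu|^{1/2}/2$ for all $\nu$. By Lemma \ref{FREE}(1), the added matrix is rapidly decreasing, so $Q_0-Q_1$ is a continuous map into the smoothing operators. By \eqref{WEIG}, $Q_0$ is an exact quantization with the two stated symmetries.

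Fix $\nu$. Let $J=\{\nu':|\rho_{\nu'}-\rho_\nu|\le1\}$ and $R=\min_J|\eta_{\nu'}|$. If $n_0$ is large, then, for every $\nu$, all the $|\eta_{\nu'}|$ with $\nu'\in J$ lie in $[R,2R]$, and $\#J\le CR^{1/4}$. Distinct numbers among the $\pm\eta_{\nu'}$ differ by at least $R^{3/4}$. Lemma \ref{FREE} therefore gives, for $\nu',\nu''\in J$,
$$|\eta_{\nu'}|^{-s_0-1}PS_{\nu'}(f_{\nu''})=\delta_{\nu'\nu''}+O(R^{-3/4}).$$
Here the contribution of $Q_1$ is $O(R^{-1})$. Since $R\ge n_0^4$ is large, this matrix has an inverse of norm at most $2$ on $\ell^\infty(J)$. We may thus take for $h_\nu$ a linear combination of the $f_{\nu''}$, $\nu''\in J$, with coefficients bounded by $2$. The bound on $h_\nu$ follows from $R\le C\la\rho_\nu\ra^{8d}$.
\end{proof}

\section{Intertwining}\label{s:inter}

We fix the quantization $Q_0$ of Proposition \ref{DUAL}. By \eqref{EIG}, $PS_{jk}(Xf)=i\omega_{jk}PS_{jk}(f)$. Hence, for some $s_1$ and every $n$,
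\begin{equation}\label{OFF}
|PS_{jk}(f)|\le C_n\la\omega_{jk}\ra^{-n}\|f\|_{s_1+n}.
\end{equation}

\subsection{Proof of Theorem \ref{MAIN}}
(1) We use the following standard fact \cite[Ch.~XII]{T}. If $b$ is a symbol of order $m$ on $\R$, then $b(P)\in\Psi^m$ has principal symbol $b(|\xi|)$, and depends continuously on $b$.

First let $a=f(z)b(r)$. Taylor's formula and Peetre's inequality give
$$b(\rho_{jk})=\sum_{l<n}\frac{(\omega_{jk}/2)^l}{l!}b^{(l)}(r_j)+O\big(\la r_j\ra^{m-n}\la\omega_{jk}\ra^{n+|m-n|}\big).$$
Therefore
\begin{equation}\label{TAY}
Q(a)=\sum_{l<n}\frac1{l!}\,Q_0\big((X/2i)^lf\big)\,b^{(l)}(P)+Z_n .
\end{equation}
By \eqref{OFF}, the matrix elements of $Z_n$ are $O\big((\la r_j\ra\la r_k\ra)^{(m-n)/2}\big)$. By Weyl's law and Sobolev embedding, the kernel of $Z_n$ is then of class $C^p$, for any given $p$, once $n$ is large. The $l$-th term of \eqref{TAY} lies in $\Psi^{m-l}$. Hence $Q(a)-Q_0(f)b(P)\in\Psi^{m-1}$. Moreover, each seminorm of this difference is bounded by a Sobolev norm of $f$ times a seminorm of $b$.

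A general $a\in S^m$ is a sum $\sum_ie_i(z)b_i(r)$, where each seminorm of $b_i$ is $O(\Lambda_i^{-\infty})$, with constants controlled by seminorms of $a$. Summing the preceding estimates proves (1).

(2) Let $A\in\Psi^m$. By (1) and induction, there are $a_l\in S^{m-l}$ with $A-Q(\sum_{l<n}a_l)\in\Psi^{m-n}$ for all $n$. If $a\sim\sum a_l$, then $A-Q(a)$ is smoothing. So we may assume that $A$ is smoothing, in which case $W_\nu(A)=O(\la\rho_\nu\ra^{-\infty})$. Take $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$, and set
\begin{equation}\label{INV}
a(z,r)=\sum_\nu W_\nu(A)\,h_\nu(z)\,\chi(r-\rho_\nu).
\end{equation}
By Proposition \ref{DUAL}, $a\in\bigcap_mS^m$ and $Q(a)=A$.

(3) By \eqref{QDEF} and \eqref{EIG}, composing $a$ with $g^t$ multiplies $W_{jk}(Q(a))$ by $e^{it\omega_{jk}}$. Composing with $G^t$ multiplies it by $e^{it\rho_{jk}\omega_{jk}}=e^{it(r_k^2-r_j^2)/2}$. These are the factors by which $\beta^t$ and $\alpha^t$ act on $W_{jk}$.

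(4) This follows from $PS_{kj}(\bar f)=\overline{PS_{jk}(f)}$, $PS_{jk}(1)=\delta_{jk}$ and $\rho_{jj}=r_j$. \qed

\subsection{Proof of Theorem \ref{HILB}}
By \eqref{QDEF}, $\|a\|_{PS}$ is the Hilbert-Schmidt norm of $Q(a)$. By \eqref{INV}, every finite matrix is the quantization of a compactly supported symbol. So $Q$ extends to a unitary operator from $\hcal_{PS}$ onto $\hcal_W$. The intertwining relations follow from Theorem \ref{MAIN}(3), and the statement on dual bases from \eqref{QDEF}. The last assertion follows from Theorem \ref{MAIN}(1),(2) and the open mapping theorem. \qed

\subsection{Proof of Corollary \ref{SEMI}}
The operator $A=Q_0(f)-\Op(f)$ lies in $\Psi^{-1}$, and so does $\dcal^nA$. Hence $|\omega_{jk}^nW_{jk}(A)|\le C\la r_j\ra^{-1}\|f\|_s$ for every $n$, which gives the first assertion.

For every real $m$, the family $a_h$ is $O(h^m)$ in $S^m$. So $Q_h(a)$ is $O(h^m)$ in $\Psi^m$ for every $m$. This says that its kernel is $O(h^\infty)$ away from the diagonal, and that its local symbols have the form $q_h(x,h\xi)$ with $q_h$ bounded in $S^{-\infty}$. Taking $m=1$ in Theorem \ref{MAIN}(1), we see that it differs from a standard semiclassical quantization of $a$ by $O(h)$. Finally $(a\circ G^t)_h=a_h\circ G^{ht}$, and Theorem \ref{MAIN}(3) applies. \qed

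\section{Further discussion: obstructions}\label{s:further}

In \S\S\ref{s:ell}--\ref{s:schr}, $M$ is a closed connected orientable surface and $P=\sqrt{-\Lap}$.

\subsection{Elliptic closed geodesics}\label{s:ell}
Let $\gamma$ be a primitive closed geodesic whose Floquet multipliers $e^{\pm2\pi i\vartheta}$ have $\vartheta$ irrational. We rescale its length to $2\pi$, and use Fermi coordinates $(s,y)$. We recall two classical constructions.

The first is the Birkhoff normal form. Near the lift of $\gamma$ to $N$, there are smooth functions $I\asymp\operatorname{dist}(\cdot,\gamma)^2$ and $f$, with $f|_\gamma=e^{is}$, such that
\begin{equation}\label{BNF}
XI=O(I^\infty),\qquad Xf=i\big(1+\Xi(I)\big)f+O(I^\infty).
\end{equation}
Here $\Xi$ is smooth and real, and $\Xi(0)=0$. The transversal quadratic part $I_2(s)$ of $I$ is invariant under the linearized flow. So its Weyl quantization has eigenvalues $\kappa(q+\frac12)$, $q=0,1,\dots$, with $\kappa>0$ independent of $s$.

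The second is that of Gaussian beams \cite{BB,Ra,Z1}. For each $q\ge0$ there are quasimodes, with $(P-\lambda_{k,q})v_{k,q}=O(k^{-\infty})$ as $k\to\infty$, such that
\begin{gather*}
\lambda_{k,q}\sim k+\vartheta(q+\tfrac12)+c_qk^{-1}+c_q'k^{-2}+\cdots,\\
v_{k,q}\sim k^{1/4}e^{iks}\sum_{n\ge0}k^{-n/2}V_{q,n}(s,k^{1/2}y).
\end{gather*}
The $V_{q,n}$ are periodic in $s$ and Schwartz in the second variable. The leading term $V_{q,0}(s,\cdot)$ is the $q$-th eigenfunction of the Weyl quantization of $I_2(s)$, and it depends only on the Jacobi equation along $\gamma$. It satisfies
$$|V_{q,0}(s,Y)|^2=\frac{H_q(Y/\ell(s))^2}{2\pi\ell(s)},$$
where $H_q$ is the normalized Hermite function and $\ell>0$ is independent of $q$. At self-intersections of $\gamma$ the branches are added. They are microlocally disjoint, so the cross terms below are $O(k^{-\infty})$.

\begin{lem}\label{OBS}
If there is an exact quantization and $c_0c_1c_2\ne0$, then
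\begin{equation}\label{REL}
(4c_1-c_0-c_2)^2=4c_0c_2 .
\end{equation}
\end{lem}

\begin{proof}
For $q=0,1,2$, put $u_{k,q}(F)=\la Q_0(F)v_{k,q},v_{k+1,q}\ra$, and
$$\epsilon_{k,q}=\lambda_{k+1,q}-\lambda_{k,q}-1\sim-c_qk^{-2}.$$
There is $p\ge1$ such that
\begin{align}
u_{k,q}\big(XF-i(1+\epsilon_{k,q})F\big)&=O(k^{-\infty})\|F\|_{C^p},\label{U1}\\
u_{k,q}(F)&=\frac1{2\pi}\int_\gamma Fe^{-is}ds+O(k^{-1/2})\|F\|_{C^p},\label{U2}
\end{align}
and, if $F=fI$ near $\gamma$,
\begin{equation}\label{U3}
k\,u_{k,q}(F)=\kappa q+d(F)+O(k^{-1/2})\|F\|_{C^p},
\end{equation}
where $d(F)=O(\|F\|_{C^p})$ is independent of $k$ and $q$. Indeed, \eqref{U1} follows from $Q_0(XF)=i[P,Q_0(F)]$. The other two follow by Taylor expanding the symbol of $Q_0(F)$ along $\gamma$, at the scale $k^{-1/2}$ of the beam. In \eqref{U3} the principal symbol vanishes to second order. The leading term is then $k^{-1}$ times the sum of the Weyl quantization of $e^{is}I_2(s)$ and of the subprincipal symbol restricted to $\gamma$. The latter is a scalar, independent of $q$.

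Let $\delta=1/(8p)$, and let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. For a smooth function $G$ of $I$, set $m_{k,q}(G)=u_{k,q}\big(fG(I)\chi(k^\delta I)\big)$. By \eqref{U2} and \eqref{U3},
\begin{equation}\label{MOM}
m_{k,q}(1)=1+O(k^{-3/8}),\qquad k\,m_{k,q}(I)=\kappa q+d_k+O(k^{-3/8}),
\end{equation}
where $d_k=O(k^{1/8})$ is independent of $q$. By \eqref{BNF} and \eqref{U1},
\begin{equation}\label{SUPP}
m_{k,q}\big((\Xi-\epsilon_{k,q})G_k\big)=O(k^{-\infty})
\end{equation}
whenever each derivative of $G_k$ on $[0,k^{-\delta}]$ is polynomially bounded in $k$.

Suppose that $\Xi$ is flat at $0$, or that $\Xi\sim bI^n$ with $bc_q>0$. Then $|\Xi-\epsilon_{k,q}|\ge|\epsilon_{k,q}|/2$ on $[0,k^{-\delta}]$ for large $k$. Taking $G_k=(\Xi-\epsilon_{k,q})^{-1}$ in \eqref{SUPP} contradicts \eqref{MOM}. Hence $\Xi\sim bI^n$ for some $n\ge1$, with $bc_q<0$ for $q=0,1,2$.

The equation $\Xi(I)=\epsilon_{k,q}$ thus has a unique small positive root
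$$I_{k,q}\sim|c_q/b|^{1/n}k^{-2/n}.$$
The smooth function $(\Xi(I)-\epsilon_{k,q})/(I-I_{k,q})$ has bounded derivatives. On a fixed interval $[0,I_0]$, its modulus is at least a constant times $I_{k,q}^{n-1}$. Taking its reciprocal as $G_k$, we get $m_{k,q}(I)=I_{k,q}m_{k,q}(1)+O(k^{-\infty})$. By \eqref{MOM},
$$k\,(I_{k,q}-I_{k,0})\longrightarrow\kappa q .$$
This is impossible if $n=1$. If $n=2$, the numbers $|c_q|^{1/2}$ are in arithmetic progression, and if $n\ge3$ they are equal. In both cases $|c_0|^{1/2}+|c_2|^{1/2}=2|c_1|^{1/2}$. As the $c_q$ have the same sign, squaring twice gives \eqref{REL}.
\end{proof}

\begin{prop}\label{PERT}
If a metric $\mathbf g$ has a closed geodesic $\gamma$ as above, there is $\varphi\in C^\infty(M)$ such that at most five of the metrics $(1+\tau\varphi)\mathbf g$, with $|\tau|$ small, admit an exact quantization.
\end{prop}

\begin{proof}
Take a short arc of $\gamma$ without self-intersection points. Let $\varphi$ be supported near this arc, and equal to $\varphi_0(s)y^4$ for small $y$, where $\varphi_0\ge0$ is not identically zero. The curve $\gamma$ remains a geodesic, with the same length and the same Jacobi equation. The Fermi coordinates change by $O(y^4)$. So the new beams $v^\tau$ have the same leading terms as the old beams $v$.

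In dimension two, $\Lap_\tau=(1+\tau\varphi)^{-1}\Lap$. The symmetry of $\Lap$ therefore gives
$$\lambda_{k,q}(\tau)^2\la(1+\tau\varphi)v^\tau,v\ra=\lambda_{k,q}(0)^2\la v^\tau,v\ra+O(k^{-\infty}).$$
As $k\to\infty$, we have $\la v^\tau,v\ra\to1$ and
$$k^2\la\varphi v^\tau,v\ra\to\frac1{2\pi}\int\varphi_0\ell^4\,ds\int Y^4H_q(Y)^2\,dY .$$
The last integral equals $\frac34(2q^2+2q+1)$. Hence, for some $C>0$,
$$(c_0,c_1,c_2)(\tau)=(c_0,c_1,c_2)(0)-C\tau\,(1,5,13).$$
The difference of the two sides of \eqref{REL} is thus a quadratic polynomial in $\tau$, with leading coefficient $(36-52)C^2\ne0$. It has at most two roots, and $c_0c_1c_2$ has at most three. Lemma \ref{OBS} excludes all other values of $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{SHARP}}
The Anosov metrics form a $C^2$-open set, so one implication follows from Theorem \ref{MAIN}. For the other, let $\ocal$ be a $C^2$-open set of smooth metrics, all admitting an exact quantization. We use the following results.
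\begin{itemize}
\item On a closed surface, there is a $C^2$-open dense set $\mathcal U$ of smooth metrics, each of which is Anosov or has a closed geodesic with Floquet multipliers on the unit circle \cite[Theorem A]{CM}.
\item The bumpy metrics, for which no Floquet multiplier of a closed geodesic is a root of unity, are dense \cite{An}.
\item Anosov metrics have no conjugate points \cite{K}, and they form the $C^2$-interior of the set of metrics without conjugate points \cite{Ru}.
\end{itemize}
By Proposition \ref{PERT}, every bumpy metric in $\ocal\cap\mathcal U$ is Anosov. So the Anosov metrics are $C^2$-dense in $\ocal$. The absence of conjugate points is a $C^2$-closed condition, so no metric in $\ocal$ has conjugate points. Since $\ocal$ is open, all its elements are Anosov. \qed

\subsection{The Schr\"odinger group alone}\label{s:schr}

\begin{prop}
There is a metric on $M$ for which no map $Q:S^0\to\Psi^0$ with the correct principal symbol satisfies $\alpha^tQ(a)=Q(a)$ for all $G^t$-invariant $a$.
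\end{prop}

\begin{proof}
Take a metric containing an isometric copy of an equatorial band of the round sphere. Following Uhlenbeck \cite{U}, a generic conformal change supported in an open set $V$ disjoint from the band makes the spectrum simple. Indeed, a multiple eigenvalue which does not split to first order under any such change would have two real orthonormal eigenfunctions whose product vanishes on $V$, contrary to unique continuation.

The great circles inside the band form a two-dimensional symplectic manifold. So there are $X$-invariant functions $f,f'\in C^\infty(N)$ whose homogeneous extensions of degree $0$ satisfy $\{f,f'\}\ne0$. The operators $Q(f)$ and $Q(f')$ would commute with $\Lap$, hence with each other. But their commutator has principal symbol $-i\{f,f'\}$.
\end{proof}

\subsection{Positivity}
We return to arbitrary $M$ and $P$. The argument below uses the idea that a positive quantization produces a quadratic form dominating the symplectic form; compare \cite{IKP}.

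\begin{prop}
If the geodesic flow is Anosov, no exact quantization with $Q_0(1)=I$ sends all non-negative functions to non-negative operators.
\end{prop}

\begin{proof}
Such a map extends to a completely positive map on $C(N)$. It therefore satisfies the Schwarz inequality $Q_0(|f|^2)\ge Q_0(f)^*Q_0(f)$. Let $\Gamma(f,f')\in C^\infty(N)$ be the symbol of order $-1$ of $Q_0(\bar ff')-Q_0(f)^*Q_0(f')$. At each point, $\Gamma$ is a non-negative Hermitian form. For real $f,f'$ we have $\Gamma(f,f')-\Gamma(f',f)=i\{f,f'\}$. By exactness, $\Gamma(U^tf,U^tf)=U^t\Gamma(f,f)$. Hence
$$|\{f\circ g^t,f'\}|^2\le4\sup\Gamma(f,f)\,\sup\Gamma(f',f')\qquad\text{for all }t .$$
The Hamiltonian vector fields of functions homogeneous of degree $0$ span the contact hyperplanes of $N$. So $dg^t$ is bounded on these hyperplanes, which contradicts the Anosov property.
\end{proof}

\end{document}
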